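\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pd}{\partial}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\X}{\mathcal X}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathsf H}
\newcommand{\hh}{\mathsf h}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{lemma}{Lemma}
\newtheorem{kor}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}

\begin{document}

\title{On the mKdV and KdV hierarchies in the Szeg\H{o} class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q53, 37K10, 34B20}

\begin{abstract}
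The Cauchy problem for every equation of the real defocusing mKdV hierarchy on
the line is solved globally for data
$$v_0=p+\pd_x\arsinh g,\qquad p,g\in L^2(\R).$$
This class has the regularity of $H^{-1}$, half a derivative below scaling, and
contains the derivative of every bounded $L^2$-function. The solution depends
continuously on $(p,g)$, with values in $C(\R,H^{-1})$. A counterexample shows
that the exponent $-1$ cannot be lowered. The result follows from a theorem on
canonical systems: the additive group of all real entire functions acts
continuously on the systems whose reflection coefficient satisfies Szeg\H{o}'s
condition near infinity. The same theorem continues the KdV hierarchy, in the
variable of a positive eigenfunction, by one derivative beyond $H^{-1}$. The
proof combines a normal family argument with a rigidity property of entire
transfer matrices. No multilinear or smoothing estimates are used.
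\end{abstract}

\keywords{mKdV and KdV hierarchies -- supercritical data -- global
well-posedness -- canonical systems -- Szeg\H{o} class}

\maketitle
\tableofcontents

\section{Introduction: One string under two towers}\label{intro}

We study the Cauchy problem on the line for the defocusing mKdV hierarchy
\begin{equation}\label{mkdv}
\pd_tv+(-1)^{j+1}\pd_x^{2j+1}v=\pd_x\mathcal N_j(v),\qquad j\ge1,
\end{equation}
with $v$ real, normalized as in Gr\"unrock's paper \cite{G}. Its first member is
$\pd_tv+\pd_x^3v=6v^2\pd_xv$, and Miura's map $u=\pd_xv+v^2$ takes the $j$th
equation to the $j$th equation of the KdV hierarchy. The scaling
$v\mapsto\lambda v(\lambda^{2j+1}t,\lambda x)$ makes $H^{-1/2}$ critical, as well
as the space $\widehat{L^1}$ of distributions with bounded Fourier transform
$\widehat v(\xi)=\int e^{-ix\xi}v\,dx$. Our aim is to pass this barrier. We begin
by rewriting the equations in a form that requires no regularity.

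For a complex Schwartz function $q$ consider the Dirac system
\begin{equation}\label{dirac}
\pd_x\varphi=\begin{pmatrix}iz&q\\ \bar q&-iz\end{pmatrix}\varphi
\end{equation}
with its Jost solutions $\varphi_+\sim e^{izx}(1,0)^T$ at $+\infty$ and
$\varphi_-\sim e^{-izx}(0,1)^T$ at $-\infty$. Their values at $x=0$ are
$a_+(1,f_+)^T$ and $a_-(f_-,1)^T$, where $a_\pm$ and $1/a_\pm$ are bounded analytic
functions in the upper half plane $\C_+$, and $|f_\pm|<1$. The reflection
coefficient is
$\varrho(z)=\lim_{x\to+\infty}e^{-2izx}\varphi_{-,1}/\varphi_{-,2}$, $z\in\R$. We
put $\sigma_3=\diag(1,-1)$ and use two classical facts \cite{BC,FT,Zh}.
\begin{itemize}
\item[(S1)] The map $q\mapsto\varrho$ is a bijection onto the Schwartz functions
with $\|\varrho\|_\infty<1$. The potential is real if and only if
$\varrho(-z)=\overline{\varrho(z)}$. It vanishes for $x>0$ if and only if
$\varrho\in H^2(\C_+)$, and then $\varrho=f_-$. By reflection the same holds for
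$f_+$ and potentials vanishing for $x<0$.
\item[(S2)] Let $\om$ be a real polynomial. The potentials $q(t)$ with reflection
coefficients $e^{2it\om}\varrho$ form a Schwartz solution of an equation of the
AKNS hierarchy. The functions $e^{\pm it\om}\varphi_\pm$ solve a second equation
$\pd_t\varphi=V\varphi$, compatible with \eqref{dirac}. Here $V$ is a polynomial
in $z$, lies in $\mathfrak{su}(1,1)$ for real $z$, and tends to $i\om\sigma_3$ as
$|x|\to\infty$. For real $q=v$ and $\om=\om_j:=4^jz^{2j+1}$ the equation is
\eqref{mkdv}.
\end{itemize}

Let $U=\left(\begin{smallmatrix}i&-i\\1&1\end{smallmatrix}\right)$ and
$J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. For real $z$ both
equations have real coefficients when written for $U\varphi$. Let
$N(t,x)\in SL_2(\R)$ solve these transformed equations at $z=0$. Then
$Y=N^{-1}U\varphi$ solves the canonical system
\begin{equation}\label{can}
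Y'=zJHY
\end{equation}
with $H=N^TN$. For real $q=v$ and odd $\om$ we can take $N=e^{-Q\sigma_3}$, where
$\pd_xQ=v$ and $Q(t,-\infty)$ is constant. This gives the string
\begin{equation}\label{string}
H=\diag(e^{-2Q},e^{2Q}),
\end{equation}
which makes sense as soon as $e^{\pm2Q}$ are locally integrable.

Now let $H(s)\ge0$ be any real symmetric matrix function on $\R$, parametrized so
that $\tr H=1$. For $z\in\C_+$ the solutions of \eqref{can} with
$\int Y^*HY\,ds<\infty$ near $\pm\infty$ are, at $s=0$, the multiples of
$(\pm m_\pm(z),1)^T$. This defines the Weyl functions $m_\pm$. Let $M(s,z)$ be the
fundamental matrix with $M(0,z)=I$, and let
$$x(s)=\int_0^s\sqrt{\det H}$$
be the \emph{optical coordinate}. For a string \eqref{string} this is the original
variable $x$. We need three results of de Branges and Krein, see \cite{dB} and
\cite[Chapters 4 and 5]{R1}.
\begin{itemize}
\item[(C1)] On either half line, $H\mapsto m_\pm$ is a homeomorphism, for the
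weak-$*$ and the locally uniform topology, onto the analytic self-maps of $\C_+$
together with the constants in $\R\cup\{\infty\}$. These constants correspond to
constant $H$ of rank one. The matrix $H$ is diagonal if and only if
$m_\pm(-\bar z)=-\overline{m_\pm(z)}$.
\item[(C2)] The matrices $M(s,\cdot)$, $s\ge0$, of all systems are exactly the
entire matrix functions $M$, real on $\R$, with $\det M=1$, $M(0)=I$ and
$(J-M^*JM)/(z-\bar z)\ge0$ in $\C_+$.
\item[(C3)] $M(s,\cdot)$ is of bounded type in $\C_+$, and
$\limsup_{y\to\infty}y^{-1}\log\|M(s,iy)\|=|x(s)|$.
\end{itemize}
By a \emph{pair} $m=(m_+,m_-)$ we mean two analytic self-maps of $\C_+$. We write
$m^s$ for the Weyl functions of $H(\cdot+s)$. For a pair we set
$f_\pm=(i-m_\pm)/(i+m_\pm)$ and use the Weyl vectors
$$\psi_+=U(1,f_+)^T,\qquad\psi_-=U(f_-,1)^T,$$
which are multiples of $(\pm m_\pm,1)^T$. If $N(0,0)=I$, these $f_\pm$ agree with
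the ones above. Let $\mathrm P[\,\cdot\,]$ be the Poisson integral and
$d\Pi=\frac{d\xi}{\pi(1+\xi^2)}$. An analytic function $r$ on $\C_+$ is
\emph{outer} if $\log|r|=\mathrm P[h]$ for some $h\in L^1(\Pi)$.

Let $\om$ be a real entire function. A \emph{link from $m$ to $\tilde m$ with phase
$\om$} is an entire matrix function $T$, real on $\R$, with $\det T=1$ and
$T(0)=I$, such that
\begin{equation}\label{link}
T\psi_\pm=e^{\pm i\om}\,r_\pm\,\tilde\psi_\pm\quad\text{in }\C_+,
\qquad\text{with outer functions }r_\pm .
\end{equation}
Links can be composed and inverted; the phases then add or change sign. In the
situation of (S2), let $T$ be the propagator from time $0$ to time $t$ for
$Y(\cdot,0)$. It is a link from the pair of $H(0,\cdot)$ to that of $H(t,\cdot)$
with phase $t\om$, since the $r_\pm$ are bounded above and below. Thus
\eqref{link} is the Lax equation in integrated form. We shall solve it.

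\section{Statement of results}

\subsection{Concerning the higher order mKdV equations}

Our data space is
$$\ZZ=\{\,p+\pd_x\arsinh g:\ p,g\in L^2(\R)\text{ real}\,\}.$$
It should be compared with $H^{-1}=\{p+\pd_xg\}$. We have $\ZZ\subset H^{-1}$, and
$\pd_xQ\in\ZZ$ for every real $Q\in L^2\cap L^\infty$. In particular $\ZZ$ lies in no
space $H^s_{\rm loc}$ with $s>-1$.

\begin{theorem}\label{main}
Let $j\ge1$. The solution map of \eqref{mkdv} on real Schwartz data has a unique
extension $\ZZ\to C(\R,H^{-1}(\R))$ with the following property. If
$(p_n,g_n)\to(p,g)$ in $L^2\times L^2$, then the solutions with data
$p_n+\pd_x\arsinh g_n$ converge in $H^{-1}(\R)$, uniformly on compact time
intervals, to the solution $v$ with datum $p+\pd_x\arsinh g$. For every $t$ we have
$v(t)\in\ZZ$, with a representation whose norm in $L^2\times L^2$ is bounded in
terms of $\|p\|_{L^2}+\|g\|_{L^2}$ only.
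\end{theorem}

The proof is given in Section \ref{entropy}. There we also see that $\ZZ$ consists
exactly of the $v=\pd_xQ$ for which both halves of the string \eqref{string} have a
spectral measure in the Szeg\H{o} class. On data with $Q\in L^2$ and a fixed bound for
$\|Q\|_\infty$, the theorem gives continuity in $H^{-1}$. This exponent is optimal.

\begin{prop}\label{counter}
Let $j\ge1$. There are real $Q,Q_n\in C_c^\infty(\R)$, bounded in
$L^2\cap L^\infty$, with $\pd_xQ_n\to\pd_xQ$ in $H^s$ for all $s<-1$, such that the
corresponding solutions of \eqref{mkdv} do not satisfy $v_n(t)\to v(t)$ in
$\mathcal D'(\R)$ for any $t>0$.
\end{prop}

In \cite{G} the question was raised whether the hierarchy can be solved, at least
for small data, in $\widehat{L^1}$ or in its subspaces of finite measures,
$\mathcal F^{-1}C_0$ and $L^1$. All three subspaces lie in $\ZZ$, with no restriction
on the size, and so does a ball of $\widehat{L^1}$.

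\begin{kor}\label{critical}
Let $v_0$ be real. Assume that it is a finite measure, or that
$v_0\in\widehat{L^1}$ and $|\widehat v_0(\xi)|\le A<\frac\pi2$ for all large $|\xi|$.
Then $v_0\in\ZZ$, and the solution depends continuously on $v_0$ in the total
variation norm or the $\widehat{L^1}$-norm, respectively. A primitive $Q(t)$ of
$v(t)$ obeys the critical bound
\begin{equation}\label{A2}
\sup_{t\in\R}\ \sup_{|I|\le1}\ \frac1{|I|^2}\int_Ie^{2Q(t)}dx\int_Ie^{-2Q(t)}dx<\infty .
\end{equation}
\end{kor}

The constant $\frac\pi2$ is the largest possible for membership in $\ZZ$, as
$v_0=\frac12\,\mathrm{p.v.}\frac1x$ shows. We do not claim that $v(t)$ stays in
$\widehat{L^1}$. The closest earlier results known to us are the following.
\begin{itemize}
\item For all $j$, Gr\"unrock \cite{G} proved local well-posedness if
$\langle\xi\rangle^s\widehat v_0\in L^{r'}$, $1<r\le2$, $s\ge\frac{2j-1}{2r'}$, and
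global well-posedness in $H^s$, $s\ge\lceil j/2\rceil$. Adams \cite{A} treated the
NLS hierarchy in such spaces.
\item For $j=1$, Harrop-Griffiths, Killip and Vi\c{s}an \cite{HKV} obtained global
well-posedness in $H^s$, $s>-\frac12$. Their theorem includes complex and focusing
equations, for which they also prove ill-posedness at and below $s=-\frac12$.
\item At critical regularity, and for $j=1$, self-similar solutions with data
$a\delta+b\,\mathrm{p.v.}\frac1x$ were constructed in \cite{PV,DK}, and their
perturbations were studied in \cite{CCV}.
\item Bessonov and Denisov \cite{BD1} characterized the strings of Szeg\H{o} class;
we rely on this in Section \ref{entropy}. In \cite{BD2} they used the conserved
Szeg\H{o} entropy to bound negative Sobolev norms of $L^2$-solutions of NLS.
\end{itemize}
As in \cite{HKV}, our solutions are limits of smooth ones, and we do not assert that
the individual terms of $\mathcal N_j(v)$ are defined. They do have an intrinsic
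characterization, to which we now turn.

\subsection{On general canonical systems}

For a pair $m$ define, almost everywhere on $\R$,
$$\Lambda=\log\frac{|m_++m_-|^2}{4\im m_+\im m_-}\in[0,\infty].$$
For Schwartz potentials $\Lambda=-\log(1-|\varrho|^2)$. Our phase space is
$$\X=\Big\{m:\ \int_{|\xi|>R}\Lambda\,d\Pi<\infty\ \text{ for some }R\Big\}.$$
Nothing is assumed about the spectrum in $[-R,R]$, or about the singular spectrum.
We say that $m_n\in\X$ converges \emph{tamely} to a pair $m$ if $m_n\to m$ locally
uniformly and
$$\lim_{R\to\infty}\limsup_{n\to\infty}\int_{|\xi|>R}\Lambda_n\,d\Pi=0 .$$

We write $m\sim m^s$ if $x(s)=0$. Let $\HH$ be the image of the measure $H\,ds$
under $s\mapsto x(s)$. It depends only on the class of $m$. Its singular part comes
from the set $\{\det H=0\}$, and its absolutely continuous part has the density
$\hh=H/\sqrt{\det H}$, so that $\det\hh=1$.

\begin{theorem}\label{action}
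Let $m\in\X$, and let $\om$ be a real entire function.
\begin{itemize}
\item[i)] There is a pair $\tilde m$ and a link from $m$ to $\tilde m$ with phase
$\om$. We have $\tilde\Lambda=\Lambda$. If $H$ is diagonal and $\om$ is odd, then
$\tilde H$ is diagonal.
\item[ii)] The pair $\tilde m$ is unique up to $\sim$. Hence
$\Phi_\om[m]=[\tilde m]$ defines an action of the additive group of real entire
functions on $\X/\!\sim$. We have $x(\pm\infty)=\pm\infty$, and $\Phi_{cz}$ is the
translation by $c$ in the variable $x$.
\item[iii)] Let $m_n\to m$ tamely, let $\om_n\to\om$ locally uniformly in $\C$, and
let $\tilde m_n\in\Phi_{\om_n}[m_n]$. Then every subsequence of $(\tilde m_n)$ has a
subsequence converging tamely to an element of $\Phi_\om[m]$. Moreover
$\tilde\HH_n\to\tilde\HH$ vaguely, and $\tilde\hh_n\to\tilde\hh$ locally in measure.
\item[iv)] Every $m\in\X$ is a tame limit of pairs of Schwartz potentials. On these,
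and for polynomial $\om$, $\Phi_{t\om}$ is the classical flow of {\rm(S2)}.
\end{itemize}
\end{theorem}

This is proved in Sections \ref{estimates} and \ref{flows}. The solution in
Theorem \ref{main} is $v(t)=\pd_xQ(t)$, where $\diag(e^{-2Q(t)},e^{2Q(t)})$ is the
density $\hh$ of $\Phi_{t\om_j}[m]$. The measure $\HH$ may also have a singular
part, which $v(t)$ does not record; the group law refers to the full state. For the
data of Corollary \ref{critical} we shall see that no singular part occurs.

Theorem \ref{action} is not restricted to odd phases. For $\om=2z^2$ the classical
flow of $\hh$ is the Schr\"odinger map equation into the hyperbolic plane, which is
gauge equivalent to the defocusing cubic NLS.

The idea of defining integrable flows through their action on Weyl functions is not
new. Kotani \cite{Ko} did so for KdV, following Sato and Segal--Wilson, and Kotani,
Wang, Xu and Zhang \cite{KWXZ} for the NLS hierarchies. They work with Weyl
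functions having asymptotic expansions at infinity, which corresponds to smooth
potentials, and they need no decay. Remling \cite{R2} described such flows by entire
transfer matrices, and Zhang \cite{Z} compares time transfer matrices to prove
uniqueness of almost periodic solutions. The new points here are that Szeg\H{o}'s
condition alone makes the links compact (Proposition \ref{compact}), and that links
are rigid without any asymptotic expansion (Proposition \ref{rigid}).

\subsection{On the KdV hierarchy}

Killip and Vi\c{s}an \cite{KV} proved that KdV is well-posed in $H^{-1}$, and Klaus,
Koch and Liu \cite{KKL} did the same for the whole hierarchy. If $1/a(k)$ is the
transmission coefficient, this is the regularity at which
$\int^\infty\log|a(k)|\,dk$ is finite. Theorem \ref{action} needs this integral only
with the weight $k^{-2}$, which corresponds to one derivative less.

Let $u$ be a real Schwartz solution of the $j$th KdV equation with
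$-\pd_x^2+u(0)>-\tau^2$, $\tau>0$. Let $\phi(t,x)$ be a positive solution of its Lax
pair at energy $-\tau^2$ that decays as $x\to-\infty$. Then
$u+\tau^2=\pd_x^2\phi/\phi$.

\begin{kor}\label{kdv}
Let $u_n$, $\phi_n$ be as above, with $j$ and $\tau$ fixed. Assume that
$\phi_n(0,\cdot)^{\pm2}\to\phi_0^{\pm2}$ in $L^1_{\rm loc}$ and
$$\lim_{R\to\infty}\limsup_{n\to\infty}\int_R^\infty\log|a_n(k)|\,\frac{dk}{k^2}=0 .$$
Then $\log\phi_n(t,\cdot)$ converges in $L^2_{\rm loc}$, locally uniformly in $t$,
and the limit depends only on $\phi_0$.
\end{kor}

The potentials $u_n$ themselves need not converge, in accordance with Molinet's
ill-posedness result below $H^{-1}$ \cite{Mo}. For $j=1$, a different change of
unknown that reaches below the $H^{-1}$-scale, locally in time, was found by
Chapouto, Correia and Ramos \cite{CCR}.

\section{Estimates for links}\label{estimates}

\subsection{Preparations}

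For a pair put $D=1-f_+f_-$ and $\ell_\pm=-\log(1-|f_\pm|^2)\ge0$. Then
\begin{equation}\label{basic}
2\le|\psi_\pm|^2\le4,\qquad\det(\psi_+,\psi_-)=2iD,\qquad
\Lambda=\ell_++\ell_-+2\log|D| .
\end{equation}
Since $\re D>0$, the function $D$ is outer. The Schwarz lemma and the
$L^2$-bound for conjugate functions give
\begin{equation}\label{D}
\frac1{|D(z)|}\ls\frac{1+|z|^2}{|D(i)|\im z},\qquad
\big\|\log|D/D(i)|\big\|_{L^2(\Pi)}\le\frac\pi2 .
\end{equation}
From \eqref{basic} we have
\begin{equation}\label{ell}
\ell_\pm\le\Lambda+2\big|\log|D|\big|,\qquad\Lambda\le\ell_++\ell_-+\log4 .
\end{equation}
If $m_n\to m$ locally uniformly, the boundary values of $f_{n,\pm}$ converge
weak-$*$. By convexity,
\begin{equation}\label{lsc}
\int_E\ell_\pm\,d\Pi\le\liminf_{n\to\infty}\int_E\ell_{n,\pm}\,d\Pi
\qquad\text{for all Borel sets }E\subset\R .
\end{equation}
In particular, tame limits belong to $\X$.

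Suppose that $m$, $\tilde m$ are pairs, that $T$ is real entire with $\det T=1$, and
that $T\psi_\pm=\e_\pm\tilde\psi_\pm$. By \eqref{basic} we have in $\C_+$
\begin{equation}\label{eps}
\max_\pm|\e_\pm|\ls\|T\|\ls|D|^{-1}\max_\pm|\e_\pm|,\qquad\e_+\e_-=D/\tilde D .
\end{equation}
Applying the first bound also to $T^{-1}$, we see that $\e_\pm$ and $1/\e_\pm$ are
bounded on bounded subsets of $\C_+$. Furthermore
$\psi_\pm^*J\psi_\pm=\pm2i(1-|f_\pm|^2)$, and $T^*JT=J$ on $\R$. Hence, almost
everywhere on $\R$,
\begin{equation}\label{bdry}
\tilde\ell_\pm=\ell_\pm+2\log|\e_\pm|,\qquad\tilde\Lambda=\Lambda .
\end{equation}

\begin{lemma}\label{shift}
a) If, in this situation, the functions $e^{\mp i\om}\e_\pm$ are of bounded type,
then there is $c\in\R$ such that $e^{\mp i(\om+cz)}\e_\pm$ are outer.

b) For $m\in\X$ and $s\in\R$, the matrix $M(s,\cdot)$ is a link from $m$ to $m^s$
with phase $x(s)z$.
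\end{lemma}

\begin{proof}
a) We have $\log|e^{\mp i\om}\e_\pm|=\mathrm P[\nu_\pm]+c_\pm\im z$ with signed
measures $\nu_\pm$. The left hand side is bounded on bounded sets, so $\nu_\pm$ are
absolutely continuous. As $\e_+\e_-$ is outer, $c_++c_-=0$.

b) The boundary values of $m_\pm$ are nonreal on a set of positive measure. The same
is then true of $m^s_\pm$, so $m^s$ is a pair. We may assume $s>0$. By (C3) and a),
$M(s,\cdot)$ is a link with a phase $cz$. By \eqref{D}, \eqref{eps} and (C3),
$|c|=x(s)$. The inequality in (C2), applied to $\psi_+$, reads
$|\e_+|^2(1-|f^s_+|^2)\le1-|f_+|^2$. The Schwarz lemma gives
$1-|f_+^s(iy)|^2\gtrsim1/y$ for $y\ge1$. Thus $|\e_+(iy)|^2\ls y$, and $c\ge0$.
\end{proof}

The next lemma is a simple case of Levinson's $\log\log$ theorem, see \cite{Koo}.

\begin{lemma}\label{levinson}
Let $u$ be subharmonic near $\{|z|\le1\}$ with $u(z)\le1/|\im z|$. Then $u\le C$ on
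$\{|z|\le\frac12\}$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $(1-|z|)u^+(z)$ attain its maximum $L>0$ at $z_1$, and put $d=(1-|z_1|)/2$. On
the disc of radius $d$ around $z_1$ we have $u\le L/d$, and hence
$u\le(L/d)^{1/2}|\im z|^{-1/2}$. The mean value inequality gives
$L/(2d)\ls L^{1/2}/d$.
\end{proof}

\subsection{Compactness}

\begin{prop}\label{compact}
Let $m_n\to m$ tamely and $\om_n\to\om$ locally uniformly. Let $T_n$ be a link from
$m_n$ to $\tilde m_n$ with phase $\om_n$. Then, along a subsequence, $\tilde m_n$
converges tamely to a pair $\tilde m$, and $T_n$ converges locally uniformly to a
link from $m$ to $\tilde m$ with phase $\om$.
\end{prop}

\begin{proof}
Step 1: Normalization. Choose $C_n\in SL_2(\R)$ mapping $\tilde\psi_{n,+}(i)$ to a
multiple of $(i,1)^T$. Then $C_n\tilde\psi_{n,\pm}$ are multiples of the Weyl vectors
$\psi^\flat_{n,\pm}$ of a pair $m_n^\flat$. For fixed $n$ the factors are bounded
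above and below, hence outer. With $S_n=C_nT_n$ we thus have
$$S_n\psi_{n,\pm}=e^{\pm i\om_n}r_{n,\pm}\psi^\flat_{n,\pm},\qquad
r_{n,\pm}\text{ outer},\qquad D_n^\flat(i)=1 .$$
By \eqref{D}, $\log|D_n^\flat|$ is bounded in $L^2(\Pi)$.

\medskip

Step 2: $S_n$ is locally bounded. Fix $R$ so large that
$\int_{|\xi|>R}\Lambda_n\,d\Pi\le1$ for large $n$, and put
$$\mu_n=\max_{[-R,R]}\log\|S_n\|,\qquad
h_n=\tfrac12\Lambda_n\mathbf 1_{\{|\xi|>R\}}+\big|\log|D_n^\flat|\big|+1 .$$
We have $0\le\mu_n<\infty$, and $h_n$ is bounded in $L^1(\Pi)$. For $|\xi|>R$,
\eqref{bdry} and \eqref{ell} give
$\log|r_{n,\pm}|\le\frac12\ell^\flat_{n,\pm}\le h_n$. For $|\xi|\le R$ we have
$\log|r_{n,\pm}|\le\mu_n+1$ by \eqref{basic}. Since $r_{n,\pm}$ is outer,
\begin{equation}\label{major}
\log|r_{n,\pm}|\le\mathrm P[h_n]+\mu_n\mathrm P[\mathbf 1_{[-R,R]}]
\qquad\text{in }\C_+ .
\end{equation}
For $|z|\ge R$ the last Poisson integral is at most $\frac12$. Moreover
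$D_n(i)\to D(i)\ne0$. So \eqref{eps} and \eqref{D} yield
$$\log\|S_n(z)\|-\tfrac12\mu_n\le\frac{C_R}{|\im z|},\qquad R\le|z|\le3R,$$
first in $\C_+$ and then, by reality, in the lower half plane. The left hand side is
subharmonic. By Lemma \ref{levinson}, rescaled to the discs of radius $R$ around
$\pm2R$, it is at most $C_R'$ on the circle $|z|=2R$. The maximum principle gives
$\mu_n\le\frac12\mu_n+C_R'$. Hence $\mu_n\le2C_R'$, and $S_n$ is bounded on
$|z|\le2R$. This holds for every large $R$.

\medskip

Step 3: The limit. In particular $C_n=S_n(0)$ is bounded. Along a subsequence
$C_n\to C$ and $T_n\to T$. The vectors $T\psi_\pm$ do not have a constant real
direction, because $m\in\X$. Hence $\tilde m_n$ converges to a pair $\tilde m$, and
the convergence is tame by \eqref{bdry}. Likewise $m_n^\flat\to m^\flat$ and
$r_{n,\pm}\to r_\pm$, with $CT\psi_\pm=e^{\pm i\om}r_\pm\psi^\flat_\pm$.

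By tameness and the $L^2(\Pi)$-bound of Step 1, the measures $h_n\,d\Pi$ are tight on
$\R$. Along a further subsequence the right hand side of \eqref{major} therefore
converges to the Poisson integral of a positive measure on $\R$, with no term linear
in $\im z$. So $r_\pm$ are of bounded type, and
$\limsup_{y\to\infty}y^{-1}\log|r_\pm(iy)|\le0$ for both signs. The constant $c$ in
Lemma \ref{shift} a) must then vanish, and $r_\pm$ are outer. Removing $C$ changes
them by outer factors.
\end{proof}

\subsection{Rigidity}

The following argument is a two-sided variant of de Branges' computation of
reproducing kernels \cite{dB}.

\begin{prop}\label{rigid}
Let $m\in\X$, and let $S$ be a link from $m$ to $\tilde m$ with phase $cz$, $c>0$.
Then $S=M(s,\cdot)$ and $\tilde m=m^s$ for some $s$ with $x(s)=c$.
\end{prop}

\begin{proof}
In $\C_+$ put
$$G=-\frac{\psi_+\psi_-^T}{\det(\psi_+,\psi_-)}
=\frac{-1}{m_++m_-}\begin{pmatrix}-m_+m_-&m_+\\-m_-&1\end{pmatrix},$$
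and set $G(\bar z)=\overline{G(z)}$ entrywise. We have $G-G^T=J$, and the symmetric
part of $G$ is the usual matrix Weyl function, which has nonnegative imaginary part.
Let $\mu\ge0$ be the matrix measure in its Herglotz representation. Fix $w\in\C_+$,
and write
$$\Delta F=\frac{F(w)-F(\bar w)}{w-\bar w},\qquad
\langle\nu\rangle=\int\frac{d\nu(\xi)}{|\xi-w|^2}.$$
Since $\det S=1$, we have $\tilde G=SGS^T$. As $S$ is entire, Stieltjes inversion
gives $\tilde\mu=S\mu S^T$. The linear terms in the Herglotz representations are
nonnegative, so
\begin{equation}\label{two}
\langle\mu\rangle\le\Delta G,\qquad\langle S\mu S^T\rangle\le\Delta(SGS^T).
\end{equation}

We claim that
\begin{equation}\label{mixed}
\langle S\mu\rangle=\Delta(SG).
\end{equation}
By \eqref{two} and the Cauchy--Schwarz inequality, $(1+\xi^2)^{-1}S\mu$ is a finite
measure. Consider
$$E(z)=S(z)G(z)-\int\Big(\frac1{\xi-z}-\frac{\xi}{1+\xi^2}\Big)S(\xi)\,d\mu(\xi).$$
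This function is entire, since $(S(z)-S(\xi))/(\xi-z)$ is. In $\C_+$ we have
$$SG=-\frac{e^{icz}r_+}{2iD}\,\tilde\psi_+\psi_-^T ,$$
which is of bounded type and tends to zero along the imaginary axis, because $c>0$.
The integral is of bounded type too, and it is $o(|y|)$ at $z=iy$. By reality the same
holds in the lower half plane. Krein's theorem on entire functions of bounded type
in both half planes shows that $E$ has exponential type zero. Since $E(iy)=o(|y|)$,
the Phragm\'en--Lindel\"of principle shows that $E$ is constant. This proves
\eqref{mixed}.

Now put $B=S(w)$, $\Gamma=B^{-1}\bar B$ and $\gamma=G(w)$. We expand
$$0\le\big\langle(I-B^{-1}S)\,\mu\,(I-B^{-1}S)^*\big\rangle$$
and use \eqref{two}, \eqref{mixed} and the transpose of \eqref{mixed}. The result is
that the following matrix, divided by $w-\bar w$, is nonnegative:
\begin{multline*}
(\gamma-\bar\gamma)-(\gamma-\Gamma\bar\gamma)
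-(\gamma^T\Gamma^{-T}-\bar\gamma^T)+(\gamma\Gamma^{-T}-\Gamma\bar\gamma)\\
=J\Gamma^{-T}-J=(\Gamma-I)J=J^{-1}\big(B^TJ\bar B-J\big)J .
\end{multline*}
Here we used $\gamma-\gamma^T=J$, and $AJA^T=J$ for $\det A=1$. After complex
conjugation this says
$$\frac{J-S(w)^*JS(w)}{w-\bar w}\ge0 .$$
By (C2), $S$ is the fundamental matrix of a system on some interval $[0,s]$. Continue
that system by the right half of $\tilde H$. Since $S\psi_+$ is a multiple of
$\tilde\psi_+$, the new system has the Weyl function $m_+$. By (C1) it is the right
half of $H$. Thus $S=M(s,\cdot)$ and $\tilde m=m^s$, and Lemma \ref{shift} b) gives
$x(s)=c$.
\end{proof}

\section{Construction of the flows -- proof of Theorem \ref{action}}\label{flows}

\emph{Part iv).} Let $\eta_n$ be an even smooth probability density supported in
$[-\frac1n,\frac1n]$. Let $\chi(z)=\int e^{iz\theta}\beta(\theta)\,d\theta$, where
$\beta\in C_c^\infty(0,\infty)$ is a probability density. For $m\in\X$ put
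$$f_{n,\pm}(z)=\big(1-\tfrac1n\big)\,\chi(z/n)\int f_\pm(z-\xi)\,\eta_n(\xi)\,d\xi .$$
These functions belong to $H^2(\C_+)$, are Schwartz on $\R$, have supremum less than
one, and converge locally uniformly to $f_\pm$. By (S1) they come from Schwartz
potentials supported on the two half lines. The sum $q_n$ of these two potentials,
with $N(0,0)=I$, defines a pair $m_n$. By convexity
$\ell_{n,\pm}\le\eta_n*\ell_\pm$. Together with \eqref{D} and \eqref{ell} this shows
that $m_n\to m$ tamely. If $H$ is diagonal, then
$f_{n,\pm}(-\bar z)=\overline{f_{n,\pm}(z)}$, and $q_n$ is real. That the classical
flows give links was shown in Section \ref{intro}.

\medskip

\emph{Part i).} Let $\om_n$ be the Taylor polynomials of $\om$. Apply Proposition
\ref{compact} to the classical links starting from $m_n$ with phase $\om_n$. This
gives a link with phase $\om$, and $\tilde\Lambda=\Lambda$ by \eqref{bdry}. In the
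diagonal case, with $\om$ odd, all $\tilde H_n$ are diagonal, and so is their limit.
By ii) the same is then true for every choice of $\tilde m$.

\medskip

\emph{Part ii).} By i), links with phase $cz$ exist for all $c\in\R$. For $c\ne0$
they are shifts by optical length $c$, by Proposition \ref{rigid} applied to the link
or to its inverse. Hence $x(\pm\infty)=\pm\infty$.

If two pairs are linked to $m$ with the same phase, they are linked to each other
with phase $0$. So let $m'\in\X$ be linked to $m''$ with phase $0$. Choose $s''$ with
$x''(s'')=1$. By Lemma \ref{shift} b) there is a link from $m'$ to $(m'')^{s''}$ with
phase $z$. By Proposition \ref{rigid}, $(m'')^{s''}=(m')^{s'}$ with $x'(s')=1$. Thus
$m''=(m')^{s'-s''}$ and $x'(s'-s'')=0$, that is, $m'\sim m''$. Conversely, equivalent
pairs are linked with phase $0$ by Lemma \ref{shift} b). The group law follows by
composing links.

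\medskip

\emph{Part iii).} The first statement is Proposition \ref{compact}. For the second it
now suffices to show that $\HH_n\to\HH$ and $\hh_n\to\hh$ whenever $m_n\to m$ tamely.

By (C1), $H_n\to H$ weak-$*$, so $M_n(s,\cdot)\to M(s,\cdot)$ for each $s$. Let $c$ be
a limit point of the bounded sequence $x_n(s)$. By Lemma \ref{shift} b) and
Proposition \ref{compact}, $M(s,\cdot)$ is a link with phase $cz$. Hence $c=x(s)$.
The $x_n$ are uniformly Lipschitz, so $x_n\to x$ locally uniformly. Since they are
monotone and $x(\pm\infty)=\pm\infty$, it follows that $\HH_n\to\HH$ vaguely.

By Lusin's theorem, a given interval contains compact sets $K$ of almost full measure
on which $\hh$ is continuous and which carry no singular mass of $\HH$. Vague
convergence gives
$$\limsup_{n\to\infty}\int_K\tr(\hh^{-1}\hh_n)\,dx\le
\limsup_{n\to\infty}\int_K\tr(\hh^{-1}d\HH_n)\le\int_K\tr(\hh^{-1}d\HH)=2|K| .$$
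The eigenvalues of $\hh^{-1}\hh_n$ are positive and have product one. So the first
integrand is at least $2$, and it is close to $2$ only where $\hh_n$ is close to
$\hh$. Thus $\hh_n\to\hh$ in measure on $K$. \qed

\medskip

In the diagonal case write $\tilde\hh=\diag(e^{-2\tilde Q},e^{2\tilde Q})$. In iii)
the functions $e^{2|\tilde Q_n|}$ are bounded in $L^1_{\rm loc}$, and therefore
\begin{equation}\label{Qconv}
\tilde Q_n\to\tilde Q\qquad\text{in }L^2_{\rm loc}(\R).
\end{equation}

\section{Entropy estimates for the mKdV hierarchy}\label{entropy}

\subsection{The entropy in physical space}

In this section all systems are diagonal. Put
$$\Sigma(m)=\int\Lambda\,d\Pi,\qquad
\K_\pm(m)=\int\ell_\pm\,d\Pi+\log(1-|f_\pm(i)|^2).$$
Equivalently, $\K_\pm=\log\im m_\pm(i)-\int\log\im m_\pm\,d\Pi\ge0$. Since $D$ is
outer,
\begin{equation}\label{split}
\Sigma=\K_++\K_-+\log\frac{|m_+(i)+m_-(i)|^2}{4\im m_+(i)\im m_-(i)},
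\end{equation}
and all three terms are nonnegative. For $k\in\Z$ let
$$I_k=[k,k+2],\qquad\E_k=\HH_{11}(I_k)\HH_{22}(I_k)-4\ge0 .$$
We use the following theorem of Bessonov and Denisov \cite[Theorem 1]{BD1}. Suppose
that $x(+\infty)=\infty$ and that $\HH$ has no atoms at the integers. Then $\K_+$ is
finite if and only if $\E_+=\sum_{k\ge0}\E_k$ is, and
\begin{equation}\label{BD}
\K_+\le c\,\E_+e^{c\E_+},\qquad\E_+\le c\,\K_+e^{c\K_+}
\end{equation}
with an absolute constant $c$. The mirror image holds for $\K_-$.

If $\HH$ has no atoms at the integers, then for $X\in\Z$ there is exactly one $s$
with $x(s)=X$. We write $m^{[X]}=m^s$ and $M^{[X]}=M(s,\cdot)$.

\begin{lemma}\label{tails}
Let $m_n$ and $m$ have finite $\Sigma$ and no atoms at the integers. Assume that
$m_n\to m$ and $M_n^{[X]}\to M^{[X]}$ locally uniformly for all $X\in\Z$. Then
$\Sigma(m_n)\to\Sigma(m)$ if and only if
\begin{equation}\label{tight}
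\lim_{X\to\infty}\limsup_{n\to\infty}\sum_{|k|>X}\E_k(m_n)=0 .
\end{equation}
In this case $m_n\to m$ tamely.
\end{lemma}

\begin{proof}
Let $r_+$ be the outer factor of the link $M^{[X]}$. By \eqref{bdry},
$$\int\big(\ell_+^{[X]}-\ell_+\big)\,d\Pi=2\log|r_+(i)| ,$$
and similarly on the left. With \eqref{split} we get
$$\Sigma(m)=\K_+(m^{[X]})+\K_-(m^{[-X]})+\Gamma_X(m),$$
where $\Gamma_X$ is a continuous function of $m_\pm(i)$ and $M^{[\pm X]}(i)$. So
$\Gamma_X(m_n)\to\Gamma_X(m)$. By \eqref{BD}, the first two terms are small if and
only if the corresponding tails of $\sum\E_k$ are small. For the fixed pair $m$ they
tend to zero as $X\to\infty$. This proves the equivalence.

If $\Sigma(m_n)\to\Sigma(m)$, then $\int(\ell_{n,+}+\ell_{n,-})\,d\Pi$ converges to
the corresponding integral for $m$, by \eqref{basic}. Subtracting \eqref{lsc} for
$E=[-R,R]$ gives
$$\limsup_{n\to\infty}\int_{|\xi|>R}(\ell_{n,+}+\ell_{n,-})\,d\Pi\le
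\int_{|\xi|>R}(\ell_++\ell_-)\,d\Pi .$$
Now \eqref{ell} shows that the convergence is tame.
\end{proof}

For a function $Q$ put $\E_k(Q)=\int_{I_k}e^{2Q}\int_{I_k}e^{-2Q}-4$. If $Q$ comes
from the density of $\HH$, then $\E_k(Q)\le\E_k$. We have
\begin{equation}\label{osc}
\E_k(Q)=\iint_{I_k\times I_k}\big(\cosh2(Q(x)-Q(y))-1\big)
\ge2\iint_{I_k\times I_k}|Q(x)-Q(y)|^2 .
\end{equation}

\begin{lemma}\label{class}
$\pd_xQ\in\ZZ$ if and only if $\sum_k\E_k(Q)<\infty$. More precisely, if
$Q=\int_0^xp+\arsinh g$, then
\begin{equation}\label{Ek}
\E_k(Q)\le C\big(\|p\|^2_{L^2(I_k)}+\|g\|^2_{L^2(I_k)}\big),
\end{equation}
where $C$ depends on $\|p\|_{L^2}+\|g\|_{L^2}$. Conversely, $p$ and $g$ can be chosen
with norms bounded in terms of $\sum_k\E_k(Q)$.
\end{lemma}

\begin{proof}
For any constant $c$, the inequality between the arithmetic and geometric mean gives
\begin{equation}\label{amgm}
\E_k(Q)+4\le\Big(\int_{I_k}\cosh2(Q-c)\Big)^2
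=\Big(2+2\|\sinh(Q-c)\|_{L^2(I_k)}^2\Big)^2 .
\end{equation}
We take $c=\int_0^kp$ and use
$|\sinh(a+b)|\le e^{|b|}|\sinh a|+|\sinh b|$. This gives \eqref{Ek}.

Conversely, equality holds in \eqref{amgm} for the constant $c=c_k$ with
$\int_{I_k}\sinh2(Q-c_k)=0$. Hence $\|\sinh(Q-c_k)\|^2_{L^2(I_k)}\le\E_k(Q)$. Since
$I_k\cap I_{k+1}$ has length one, $|c_{k+1}-c_k|^2\ls\E_k(Q)+\E_{k+1}(Q)$. Let $Q_1$
be piecewise linear with $Q_1(k)=c_k$. Then $p=\pd_xQ_1$ and $g=\sinh(Q-Q_1)$ are as
required.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $v_0=p+\pd_x\arsinh g$, put $Q=\int_0^xp+\arsinh g$, and let $m$ be the pair of the
string \eqref{string}. By \eqref{Ek} and \eqref{BD}, $\K_\pm(m)$ are bounded in terms
of $\|p\|_{L^2}+\|g\|_{L^2}$. The same holds for the last term in \eqref{split}.
Indeed, the integrals of $H$ over $[0,1]$ and $[-1,0]$ lie between $C^{-1}I$ and $CI$.
Weak limits of such systems are not constant of rank one on either half line. So by
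(C1) the values $m_\pm(i)$ stay in a compact subset of $\C_+$. Therefore
\begin{equation}\label{Sigma}
\Sigma(m)\le C(\|p\|_{L^2}+\|g\|_{L^2}),
\end{equation}
and $m\in\X$.

Let $\diag(e^{-2Q(t)},e^{2Q(t)})$ be the density of $\Phi_{t\om_j}[m]$, and define
$v(t)=\pd_xQ(t)$. Adding a constant to $Q$ conjugates all links by a constant diagonal
matrix and adds the same constant to $Q(t)$. So $v(t)$ depends only on $v_0$. For
Schwartz data it is the classical solution, by Theorem \ref{action}.

The quantity $\Sigma$ is conserved by all $\Phi_\om$, including the translations. Fix
$t$, and translate so that $\HH(t)$ has no atoms at the integers. By \eqref{split},
\eqref{Sigma}, and \eqref{BD} applied at the base points $0$ and $-1$,
\begin{equation}\label{apriori}
\sum_k\E_k(\Phi_{t\om_j}[m])\le C(\|p\|_{L^2}+\|g\|_{L^2}).
\end{equation}
With Lemma \ref{class} this gives the last assertion of the theorem.

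Now let $(p_n,g_n)\to(p,g)$ in $L^2\times L^2$ and $t_n\to t$. It remains to prove that
$v_n(t_n)\to v(t)$ in $H^{-1}$, and it suffices to do so along a subsequence. We have
$e^{\pm2Q_n}\to e^{\pm2Q}$ in $L^1_{\rm loc}$. Hence the fundamental matrices and the
Weyl functions converge. Moreover \eqref{tight} holds by \eqref{Ek}. By Lemma
\ref{tails}, $m_n\to m$ tamely and $\Sigma(m_n)\to\Sigma(m)$.

Let $\tilde m_n\in\Phi_{t_n\om_j}[m_n]$ and $\tilde m\in\Phi_{t\om_j}[m]$. After a
common translation, none of the countably many measures $\tilde\HH_n$, $\tilde\HH$ has
an atom at an integer. Then each class contains only one pair, and
$\tilde m_n\to\tilde m$ tamely by Theorem \ref{action}. By Propositions \ref{compact}
and \ref{rigid}, also $\tilde M_n^{[X]}\to\tilde M^{[X]}$ for all $X\in\Z$. Since
$\Sigma$ is conserved, Lemma \ref{tails} now shows that \eqref{tight} holds for
$\tilde m_n$. Put $d_n=Q_n(t_n)-Q(t)$. By Plancherel's theorem,
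$$\|\pd_xd_n\|^2_{H^{-1}}\ls\iint_{|x-y|\le1}|d_n(x)-d_n(y)|^2
\le\sum_k\iint_{I_k\times I_k}|d_n(x)-d_n(y)|^2 .$$
Each term tends to zero by \eqref{Qconv}. The tails of the sum are uniformly small by
\eqref{osc} and \eqref{tight}. This proves the convergence. The extension is unique
because Schwartz functions are dense in $L^2\times L^2$. \qed

\subsection{Critical data -- proof of Corollary \ref{critical}}

Let $\zeta\in C_c^\infty(\R)$ be even, with $0\le\zeta\le1$ and $\zeta=1$ on a large
interval containing $[-1,1]$. Write $v_0=p+\pd_xQ_2$ with
$\widehat p=\zeta\widehat v_0$ and $\widehat Q_2=(1-\zeta)\widehat v_0/(i\xi)$. Then
$p$ and $Q_2$ lie in $L^2$ and depend continuously on $v_0$.

If $v_0$ is a measure, $Q_2$ is its convolution with a bounded function. So
$g=\sinh Q_2\in L^2$ depends continuously on $v_0$ too.

In the second case we can arrange that $|\widehat Q_2|\le A/|\xi|$. Let $\lambda$ be so
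large that the set $\{|Q_2|>\lambda\}$ has measure $\delta\le1$. Let $b$ be the sign of
$Q_2$ on this set and zero elsewhere. Then $\|\widehat b\|_\infty\le\delta$ and
$\|\widehat b\|_{L^2}^2=2\pi\delta$. Splitting the integral at $|\xi|=1/\delta$ we get
$$\lambda\delta\le\int Q_2\,b\,dx\le
\frac A{2\pi}\int_{|\xi|\ge1}\frac{|\widehat b(\xi)|}{|\xi|}\,d\xi
\le\frac{A\delta}\pi\log\frac1\delta+\frac{A\delta}{\sqrt\pi}.$$
Hence $\delta\ls e^{-\pi\lambda/A}$. As $\pi/A>2$, we have $g=\sinh Q_2\in L^2$. The
bound is locally uniform in $v_0$, so $g^2$ is uniformly integrable, and $g$ depends
continuously on $v_0$.

In both cases these estimates are uniform for the data $\theta v_0(\theta\,\cdot)$,
$0<\theta\le1$. Their pairs are $m(z/\theta)$, and this rescaling takes links to links.
So \eqref{apriori} holds at every scale $\theta\le1$, and for all but countably many
translates of the grid. It follows that
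$$\HH_{11}(I)\,\HH_{22}(I)\le C|I|^2\qquad\text{for all times and all }|I|\le1 .$$
This contains \eqref{A2}. By the Cauchy--Schwarz inequality it also gives
$$\HH_{11}(I)\le C|I|^2\Big(\int_Ie^{2Q}\Big)^{-1}\le C\int_Ie^{-2Q},$$
and likewise for $\HH_{22}$. Thus $\HH$ has no singular part at any time. \qed

\section{A counterexample -- proof of Proposition \ref{counter}}

Fast oscillations lengthen a string, and the solution sees this as a translation. To
prove it we shift a contour in the Marchenko equation, a device used for KdV by Rybkin
\cite{Ry}. For a real Schwartz solution of \eqref{mkdv} put
$$F(t,y)=\frac1{2\pi}\int_\R\varrho(z)\,e^{2it\om_j(z)+izy}\,dz ,$$
where $\varrho$ belongs to the datum. Let $\mathbb F_x$ be the integral operator on
$(0,\infty)$ with kernel $F(t,2x+y+y')$. The Marchenko equation \cite{FT} says that
\begin{equation}\label{march}
v(t,x)=2\big[(1-\mathbb F_x^2)^{-1}F(t,2x+\cdot)\big](0).
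\end{equation}

Choose real, nonzero $Q\in C_c^\infty(-3,-2)$ and $\chi\in C_c^\infty(-1,0)$, and put
$Q_n=Q+\chi(x)\sin nx$. These functions have the stated bounds, and
$\pd_xQ_n\to\pd_xQ$ in $H^s$ for $s<-1$. On $[-1,0]$ the strings \eqref{string} converge
weakly to $\beta(x)I$, where
$$\beta(x)=\frac1{2\pi}\int_0^{2\pi}\cosh\big(2\chi(x)\sin\theta\big)\,d\theta\ge1 .$$
So their transfer matrices across $[-1,0]$ converge to $e^{(1+\sigma)zJ}$, with
$\sigma=\int(\beta-1)\,dx>0$. For $Q$ itself this matrix is $e^{zJ}$. All data vanish
for $x>0$. By (S1) the reflection coefficients are therefore analytic in $\C_+$ and
bounded by one, and $\varrho_n\to e^{2i\sigma z}\varrho$ there.

Fix $t>0$. The function $e^{2it\om_j}$ is bounded in the strip $0\le\im z\le1$, and it
is $O(e^{-c|z|^{2j}})$ on $\im z=1$. Moving the contour to this line we get
$$|F_n(t,y)|\le C_te^{-y},\qquad F_n(t,y)\to F(t,y+2\sigma).$$
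For large $x$ the Neumann series in \eqref{march} converges uniformly in $n$. Hence
$$v_n(t,x)\to v(t,x+\sigma)$$
boundedly on a half line $x>X$.

If also $v_n(t)\to v(t)$ in $\mathcal D'$, then $v(t)$ is periodic on this half line,
and so it vanishes there. By (S1) the same holds for $F(t,\cdot)$ on a half line. The
shifted contour shows that $F(t,\cdot)$ is entire. Thus $F=0$, $\varrho=0$ and $Q=0$,
a contradiction. \qed

\section{The higher order KdV equations -- proof of Corollary \ref{kdv}}

Let $u$ be a real Schwartz solution of the $j$th KdV equation, and let
$y_\pm\sim e^{\pm ikx}$ be the Jost solutions of $-y''+uy=k^2y$. The functions
$e^{\pm it\om_j(k)}y_\pm$ solve the time part
$\pd_ty=W\pd_xy-\frac12(\pd_xW)y$ of the Lax pair, where $W$ is a real polynomial in
$k^2$. For $z\in\C_+$ put $k=\sqrt{z^2-\tau^2}\in\C_+$. If $y$ solves the
Schr\"odinger equation, then
$$Y=\big(z^{-1}(\phi y'-\phi'y),\ y/\phi\big)^T$$
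solves \eqref{can} with $H=\diag(\phi^{-2},\phi^2)$. This is the string \eqref{string}
with $Q=\log\phi$. Its Weyl solutions come from $y_\pm$. Computing Wronskians we find
$$\Lambda(\xi)=2\log\big|a\big(\sqrt{\xi^2-\tau^2}\,\big)\big|,\qquad|\xi|>\tau .$$

In the variables $(\phi y'-\phi'y,\,y/\phi)$, the propagator from time $0$ to time $t$ at
$x=0$ is real entire in $z^2$ and has determinant one. At $z=0$ it fixes $(0,1)^T$,
since $y=\phi$ solves the Lax pair. Hence the propagator $T$ for $Y$ is real entire in
$z$, and $T(0)=I$.

Let $\om$ be the polynomial part at infinity of $4^j(z^2-\tau^2)^{j+\frac12}$. It is odd,
and $\om_j(k)-\om(z)\to0$ as $z\to\infty$. Moreover $y_\pm\to1$ and $y_\pm'/z\to\pm i$ at
$x=0$, as $z\to\infty$ in $\C_+$. So \eqref{link} holds with the phase $t\om$ and with
functions $r_\pm$ that are bounded above and below near infinity. By \eqref{eps} they are
so on all of $\C_+$, and hence they are outer. Thus the KdV flow moves the string of
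$\phi$ by $\Phi_{t\om}$.

The assumptions of the corollary say that the pairs of the initial strings converge
tamely to the pair of $\diag(\phi_0^{-2},\phi_0^2)$. The assertion now follows from
Theorem \ref{action} and \eqref{Qconv}. \qed

\end{document}
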